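# Piecewise rigid variations and critical surfaces

Claude

*Autonomous unpublished manuscript*

## Stationary points of the Möbius energy are $C^{1,\alpha}$ in every dimension

**Abstract.** We show that a closed Lipschitz submanifold of any dimension and codimension is of class $C^{1,\alpha}$ if it has finite Möbius energy, in the sense of Kusner and Sullivan, and is stationary for this energy. The same holds for the scale-invariant tangent-point energies. The proof applies to Ahlfors regular rectifiable sets and uses neither a parametrization nor Möbius invariance. As a consequence, round spheres are the only closed stationary submanifolds of small Möbius energy, where the threshold depends on the Ahlfors constant.

**Contents**

1. Introduction
2. Energy space and Euler–Lagrange equation: Proof of Theorem 1
3. Dirichlet growth: Proof of Theorem 3
4. Regularity and rigidity: Proofs of Theorems 2 and 4

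A. Appendix

## 1 Introduction

O'Hara's Möbius energy [OH] measures how close a knotted curve comes to intersecting itself. Kusner and Sullivan [KS] carried it over to oriented $m$-dimensional submanifolds $\Sigma\subset\mathbb R^n$ by setting

$$E_{KS}(\Sigma)=\int_\Sigma\int_\Sigma\frac{(1-\cos\vartheta(x,y))^m}{|x-y|^{2m}}\,d\mathcal H^m(x)\,d\mathcal H^m(y).$$

Here $\vartheta$ is the angle between two oriented $m$-spheres through $x$ and $y$, one tangent to $\Sigma$ at $x$ and the other at $y$. For $m=1$ the cosine formula of Doyle and Schramm identifies $E_{KS}+4$ with O'Hara's energy. A related family consists of the scale-invariant tangent-point energies

$$TP_p(\Sigma)=\int_\Sigma\int_\Sigma\frac{\operatorname{dist}(y,x+T_x\Sigma)^p}{|x-y|^{2m+p}}\,d\mathcal H^m(x)\,d\mathcal H^m(y),\qquad p>m.$$

For curves, the regularity of stationary points is well understood. Local minimizers of the Möbius energy are smooth by work of Freedman, He and Wang [FHW] and He [He]. Blatt, Reiter and Schikorra [BRS1] extended this to all stationary curves of finite energy, and Blatt and Vorderobermeier [BV] proved analyticity. Hölder continuity of the tangent is known for degenerate scale-invariant O'Hara energies [BRS2] and tangent-point energies [BRSV]. All these arguments work with the arc-length parametrization.

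For $m\ge2$, the available regularity results concern sets of finite energy. Above the scale-invariant exponent, finite tangent-point energy already implies $C^{1,\alpha}$-regularity [SvdM, Bl]. For energies of Kusner–Sullivan type, Käfer and von der Mosel [KvdM] showed that finite energy and a mild flatness condition force a set to be a Lipschitz submanifold. See also [DvdM] for the minimality of spheres and [YBSC] for numerical work. In the scale-invariant case finite energy does not imply $C^1$, as the graph of $u_1\sin\log\log(1/|u|)$ near $u=0$ shows. To our knowledge, it has been open in every dimension $m\geq 2$ whether stationarity excludes such singularities. We prove that it does.

Let $1\le m<n$ and $p>m$. All balls are closed. We call a closed set $\Sigma\subset\mathbb R^n$ of positive, possibly infinite, diameter *admissible* if it is countably $m$-rectifiable and $\mu=\mathcal H^m\llcorner\Sigma$ satisfies, for some $\Lambda\geq1$ and all $x\in\Sigma$,

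$$\mu(B_r(x))\le\Lambda r^m\quad(r>0),\qquad \mu(B_r(x))\ge\Lambda^{-1}r^m\quad(0<r\le\operatorname{diam}\Sigma).\tag{1.1}$$

Every compact submanifold with bi-Lipschitz charts is admissible.

Let $\mathbb G$ be the Grassmannian of either oriented or unoriented $m$-planes. Oriented planes are regarded as unit $m$-vectors, and unoriented ones as orthogonal projections. We write $P_\tau$ for the projection onto $\tau$, $Q_\tau=I-P_\tau$, and $S_e$ for the reflection in $e^\perp$. Let $\tau_x\in\mathbb G$ be a Borel choice of approximate tangent planes of $\Sigma$. For $x\ne y$ in $\Sigma$ put

$$s=|x-y|,\qquad e=\frac{y-x}{s},\qquad d\nu=\frac{d\mu(x)\,d\mu(y)}{s^{2m}}.$$

We consider the energies

$$\mathcal E(\Sigma)=\iint|\Xi(e,\tau_x,\tau_y)|^p\,d\nu,$$

where $\Xi$ is a smooth map from $\mathcal M=\mathbb S^{n-1}\times\mathbb G\times\mathbb G$ to a Euclidean space with the following properties.

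- **(H1)** $\Xi$ vanishes on the set $\mathcal F=\{(e,\tau,\tau):e\in\tau\}$ of flat configurations.
- **(H2)** $|\Xi|$ is invariant under $SO(n)$.
- **(H3)** For some $c>0$, either $\mathbb G$ is oriented and $|\Xi(e,\tau,\tau')|\ge c|\tau+S_e\tau'|$, or $\mathbb G$ is unoriented and $|\Xi(e,\tau,\tau')|\ge c|Q_\tau e|$.

The sphere through $x$ that is tangent to $\tau_y$ at $y$ has the oriented tangent plane $-S_e\tau_y$ at $x$. Hence $\Xi=2^{-1/2}(\tau+S_e\tau')$ gives $|\Xi|^2=1-\cos\vartheta$, and $p=2m$ yields $E_{KS}$. The choice $\Xi=Q_\tau e$ yields $TP_p$.

We measure the deviation from flatness by

$$b(x,y)=|\tau_x-\tau_y|+|Q_{\tau_x}e|+|Q_{\tau_y}e|.$$

**Theorem 1 (Energy space and first variation).** *An admissible set has finite energy if and only if $\iint b^p\,d\nu<\infty$. If it is unbounded, then $\iint b^p\,d\nu\le C\mathcal E(\Sigma)$.*

*Suppose the energy is finite. Let $\Phi_\varepsilon$ be a smooth family of diffeomorphisms, equal to the identity outside a compact set, with $\Phi_0=\mathrm{id}$ and initial velocity $X$. Then*

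$$\delta\mathcal E(\Sigma;X):=\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\mathcal E(\Phi_\varepsilon(\Sigma))=\iint\ell[X]\,d\nu,$$

*with $\ell[X]$ as in (2.4).*

We call $\Sigma$ *stationary* if its energy is finite and $\delta\mathcal E(\Sigma;X)=0$ for all $X\in C_c^\infty(\mathbb R^n,\mathbb R^n)$.

**Theorem 2 (Stationary sets are $C^{1,\alpha}$).** *There is $\alpha=\alpha(m,n,p,\Lambda,\Xi)\in(0,1)$ such that every admissible stationary set is locally contained in an $m$-dimensional $C^{1,\alpha}$-submanifold. If the set is a topological $m$-manifold without boundary, it is itself a $C^{1,\alpha}$-submanifold.*

*In particular, closed Lipschitz submanifolds that are stationary for $E_{KS}$, or for $TP_p$ with $p>m$, are of class $C^{1,\alpha}$.*

This is deduced from a decay estimate. Put $\sigma=\min\{m,p-m\}/p$ and

$$W(x_0,R)=\iint b^p\left(\frac R{\max\{R,|x-x_0|,|y-x_0|\}}\right)^{\sigma}d\nu .$$

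**Theorem 3 (Dirichlet growth).** *There are $\varepsilon_0,\theta\in(0,1)$, depending only on $m,n,p,\Lambda,\Xi$, with the following property. If $\Sigma$ is admissible and stationary, $x_0\in\Sigma$, $R\le\operatorname{diam}\Sigma$ and $W(x_0,R)\le\varepsilon_0$, then*

$$W(x_0,\theta R)\le\tfrac12W(x_0,R).$$

Applied on large scales, the same estimate gives rigidity.

**Theorem 4 (Energy gap).** *There is $\varepsilon_1=\varepsilon_1(m,n,\Lambda)>0$ such that every admissible stationary set for $E_{KS}$ with $E_{KS}(\Sigma)\le\varepsilon_1$ lies in a round $m$-sphere or an $m$-plane.*

The starting point is the key idea of [BRS1]. There the equation is tested with variations that turn the tangent by an antisymmetric matrix. This removes the critical term and leaves a remainder of higher order, from which Dirichlet growth follows. The authors of [BRS1] expect their methods to extend to higher dimensions, but treat only curves.

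Two obstacles arise for $m\ge2$. First, rotations of the tangent planes cannot be prescribed independently at different points. Second, the growth exponent is $p>2$. In that range antisymmetry by itself need not imply continuity, as recent examples for $n$-Laplace systems show [MS, Sch].

We glue the test field from infinitesimal rigid motions, so that the critical term survives only on the seams between the pieces. We then place the seams away from the points where the energy concentrates. The resulting packing estimate, Lemma 3.1, makes the critical term of higher order for every $p>1$. Patching local rotations is familiar from plate theory [FJM], and Euclidean invariance also underlies the regularity theory of Willmore surfaces [Ri]. The packing estimate is in the spirit of the Carleson conditions of [DS].

We make no claim beyond $C^{1,\alpha}$. For $p>2$ the equation is degenerate, and we do not know the optimal regularity.

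## 2 Energy space and Euler–Lagrange equation: Proof of Theorem 1

Constants $C$ depend only on $m,n,p,\Lambda,\Xi$. Matrices carry the operator norm, and we write $P_x=P_{\tau_x}$, $Q_x=Q_{\tau_x}$. Conditions below a double integral describe its domain in $\Sigma\times\Sigma$.

The function $b$ is bounded and symmetric. It is comparable to the distance of $(e,\tau_x,\tau_y)$ from $\mathcal F$, so (H1) gives $|\Xi|\le Cb$. The converse holds in an integrated form.

**Lemma 2.1 (Coercivity).** *For every $\eta>0$ there is $L\ge2$, depending only on $\eta,m,n,p,\Lambda,\Xi$, with the following property. Let $D\subset\Sigma$ be a Borel set, let $0\le\delta<\rho\le\operatorname{diam}\Sigma/L$, and let $D'$ be the closed $L\rho$-neighborhood of $D$. Then*

$$\iint_{x\in D,\ \delta<s\le\rho}b^p\,d\nu\le L\iint_{D'\times D'}|\Xi|^p\,d\nu+\eta\iint_{x\in D,\ \delta<s\le L\rho}b^p\,d\nu .$$

*Proof.* **Oriented case.** For a unit vector $f$ we have $S_f\tau=\tau-2f\wedge(f\lrcorner\tau)$, and hence

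$$\tau+S_f\tau=2|Q_\tau f|^2\tau-2\,Q_\tau f\wedge(f\lrcorner\tau).$$

The two terms on the right are orthogonal. It follows that

$$|\tau+S_f\tau|=2|Q_\tau f|,\qquad |S_f\tau-S_{f'}\tau|\le C\big(|Q_\tau(f-f')|+|Q_\tau f|\,|f-f'|\big).\tag{2.1}$$

Put $\xi(x,y)=|\tau_x+S_e\tau_y|$, so that $\xi\le C|\Xi|$. The first identity in (2.1) gives

$$b(x,y)\le\xi(x,y)+2|\tau_x-\tau_y|.$$

Let $\kappa\ge4$, let $N$ be as in (A.2), and take $w\in\Sigma$ with $\kappa s<|w-x|\le N\kappa s$. Set $f=(x-w)/|x-w|$ and $f'=(y-w)/|y-w|$. Then $|f-f'|\le2/\kappa$ and

$$|Q_w(f-f')|\le\frac C\kappa\big(|Q_we|+|Q_wf|\big)\le\frac C\kappa\big(b(x,y)+b(x,w)\big).$$

We also have

$$|\tau_x-\tau_y|\le\xi(x,w)+\xi(y,w)+|S_f\tau_w-S_{f'}\tau_w|.$$

Apply (2.1) and absorb the term $Cb(x,y)/\kappa$. For large $\kappa$ this yields

$$b(x,y)\le C\big(\xi(x,y)+\xi(x,w)+\xi(y,w)\big)+\frac C\kappa\, b(x,w).\tag{2.2}$$

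Raise (2.2) to the power $p$ and average over $w$. By (A.2) the available points $w$ have measure at least $(\kappa s)^m$. Then integrate with respect to $\nu$. For fixed $x$ and $w$, the integral of $(\kappa s)^{-m}s^{-2m}$ over the relevant $y$ is at most $C\kappa^m|x-w|^{-2m}$. The analogous bound holds for fixed $y$ and $w$.

The last term in (2.2) therefore contributes with the factor $C\kappa^{m-p}$. Since $p>m$, we can make this factor smaller than $\eta$. It remains to take $L\geq\max\{N\kappa,C\kappa^m\}$.

**Unoriented case.** Here we use the usual comparison of tangent planes, cf. [SvdM]. We have $|P_x-P_y|=|Q_yP_x|$. Let $v\in\tau_x$ be a unit singular vector of $Q_yP_x$ for the largest singular value, so that $|Q_yP_xu|\ge|Q_yP_x|\,|\langle v,u\rangle|$ for all $u$.

The points $w\in B_s(x)$ with

$$|\langle v,w-x\rangle|+|Q_x(w-x)|\le\gamma s$$

lie within $\gamma s$ of an $(m-1)$-dimensional disc of radius $s$. By (1.1) they have measure at most $C\gamma s^m$. Fix $\gamma$ so small that this is at most half of $\Lambda^{-1}s^m$. All other $w\in\Sigma\cap B_s(x)$ satisfy

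$$\gamma s\,|P_x-P_y|\le|Q_y(w-y)|+|Q_y(y-x)|+2|Q_x(w-x)|.$$

Thus $b(x,y)$ is bounded by a constant times the sum of $|\Xi|$ at the pairs $(x,y)$, $(y,x)$, $(x,w)$ and $(y,w)$. Average the $p$-th power over these $w$ and integrate with respect to $\nu$. By (A.1), this proves the claim even with $\eta=0$. ∎

Next we describe the first variation. For $\mathbf c=(e,\tau,\tau')\in\mathcal M$, a vector $v$ and matrices $A,A'$, let $\dot\Xi$ be the derivative at $\varepsilon=0$ of

$$\Xi\Big(\frac{e+\varepsilon v}{|e+\varepsilon v|},\,(I+\varepsilon A)\tau,\,(I+\varepsilon A')\tau'\Big).$$

Put

$$\ell(\mathbf c;v,A,A')=p|\Xi|^{p-2}\langle\Xi,\dot\Xi\rangle+|\Xi|^p\big(\operatorname{tr}AP_\tau+\operatorname{tr}A'P_{\tau'}-2m\langle e,v\rangle\big),\tag{2.3}$$

where the first term is zero if $\Xi=0$. For a vector field $X$ we set

$$\ell[X](x,y)=\ell\Big(e,\tau_x,\tau_y;\ \frac{X(y)-X(x)}s,\ DX(x),\ DX(y)\Big).\tag{2.4}$$

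For a matrix $A$, the symbol $\ell[A]$ refers to the linear field $x\mapsto Ax$.

**Lemma 2.2 (Structure of the first variation).** *We have*

$$|\ell(\mathbf c;v,A,A')|\le Cb^{p-1}\big(|v|+|AP_\tau|+|A'P_{\tau'}|\big),\tag{2.5}$$

$$|\ell[A]|\le Cb^p\,|A+A^T|,\tag{2.6}$$

$$\big|\ell[Q_x]-p|\Xi|^p\big|\le Cb^{p+1}.\tag{2.7}$$

*Proof.* The derivative $\dot\Xi$ depends linearly on $v$, $AP_\tau$ and $A'P_{\tau'}$. Together with $|\Xi|\le Cb$, this gives (2.5).

Invertible linear maps preserve $\mathcal F$. For the triple $(Ae,A,A)$, the function $\dot\Xi$ therefore vanishes on $\mathcal F$, and so $|\dot\Xi|\le Cb|A|$. Hence $|\ell[A]|\le Cb^p|A|$. By (H2), $\ell[A]=0$ for antisymmetric $A$, and (2.6) follows.

In (2.7) we may assume that $b$ is small, by (2.6). Write $e=(e_0+u)/|e_0+u|$ with a unit vector $e_0\in\tau_x$ and $u\perp\tau_x$. Write $\tau_y$ as the graph of a linear map $U:\tau_x\to\tau_x^\perp$. Then $|u|+|U|\le Cb$.

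The map $I+\varepsilon Q_x$ fixes $e_0$ and $\tau_x$ and multiplies $(u,U)$ by $1+\varepsilon$. Since $\Xi$ vanishes at $(u,U)=0$, Taylor's formula gives $\dot\Xi=\Xi+O(b^2)$. The bracket in (2.3) is $O(b^2)$ as well, which proves (2.7). ∎

*Proof of Theorem 1.* Clearly $\mathcal E(\Sigma)\le C\iint b^p\,d\nu$.

Conversely, apply Lemma 2.1 with $\eta=\frac12$, a bounded set $D$ and $\delta>0$. The integrals of $b^p$ are finite by (A.1), so we may absorb. The pairs with $x\in D$ and $s>\rho$ contribute at most $C\mu(D)\rho^{-m}$. Letting $\delta\to0$, we obtain

$$\iint_{x\in D}b^p\,d\nu\le2L\,\mathcal E(\Sigma)+C\mu(D)\rho^{-m}.$$

If $\Sigma$ is compact, take $D=\Sigma$ and $\rho=\operatorname{diam}\Sigma/L$. Otherwise let $\rho\to\infty$ and then exhaust $\Sigma$.

By the area formula, $\mathcal E(\Phi_\varepsilon(\Sigma))$ is a $\nu$-integral over $\Sigma\times\Sigma$. Its integrand has the derivative $\ell[X]$ at $\varepsilon=0$. The deformed configuration lies within $O(\min\{s,1\})$ of the image of $(e,\tau_x,\tau_y)$ under $D\Phi_\varepsilon(x)$. Its distance from $\mathcal F$ is therefore $O(b+\min\{s,1\})$.

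By (2.5) and (2.6), the $\varepsilon$-derivative of the integrand is $O\big((b+\min\{s,1\})^p\big)$, uniformly for small $\varepsilon$. It vanishes unless $x$ or $y$ lies in a fixed compact set. This majorant is integrable by (A.1), since $p>m$. Dominated convergence completes the proof. ∎

## 3 Dirichlet growth: Proof of Theorem 3

Fix $x_0\in\Sigma$ and $R\le\operatorname{diam}\Sigma$, and write $W=W(x_0,R)$. By a *scale* we mean a number $2^{-j}R$ with $j\in\mathbb N_0$. Let $\lambda$ be the measure

$$\lambda(D)=\iint_{x\in D,\ x,y\in B_{16R}(x_0)}b^p\,d\nu .$$

Its total mass is at most $CW$.

### 3.1 Estimate of the critical term

For every scale $t$ we construct a finite set $\mathcal C_t\subset\Sigma_0:=\Sigma\cap B_{8R}(x_0)$, one point at a time. Among the points of $\Sigma_0$ at distance at least $t$ from all those already selected, choose one that maximizes $c\mapsto\lambda(B_{t/10}(c))$. The maximum exists by upper semicontinuity. Stop when no such point is left.

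The set $\mathcal C_t$ is $t$-separated, and the balls $B_t(c)$, $c\in\mathcal C_t$, cover $\Sigma_0$. The seams of our test fields will lie in

$$U_t=\Sigma_0\setminus\bigcup_{c\in\mathcal C_t}B_{t/4}(c).$$

We put $\beta(c,t)=\lambda(U_t\cap B_t(c))$.

**Lemma 3.1 (Packing of the seams).** *With $p'=p/(p-1)$,*

$$\sum_t\sum_{c\in\mathcal C_t}\beta(c,t)^{p'}\le C\lambda(\mathbb R^n)^{p'}\le CW^{p'}.$$

For an arbitrary choice of nets, this sum need not be bounded in terms of $\lambda(\mathbb R^n)$.

### 3.2 Estimate on a band of scales

For $c\in\Sigma$ and $0<t\leq\operatorname{diam}\Sigma$ let

$$a(c,t)^p=t^{-2m}\iint_{B_{8t}(c)\times B_{8t}(c)}b^p\,d\mu\,d\mu .$$

Pairs in this domain satisfy $s\le16t$. Summing a geometric series and using bounded overlap, we get

$$\sum_t\sum_{c\in\mathcal C_t}a(c,t)^p\le CW.\tag{3.1}$$

By Fubini's theorem and (1.1), there is a *reference point* $y\in\Sigma\cap B_t(c)$ whose *deviation*

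$$g(x)=|\tau_x-\tau_y|+t^{-1}|Q_y(x-y)|$$

satisfies

$$t^{-m}\int_{B_{8t}(c)}g^p\,d\mu\le Ca(c,t)^p.\tag{3.2}$$

Here we used that $g\le9b(\cdot,y)$ on $B_{8t}(c)$. Finally, put $k_t(s)=\min\{s/t,t/s\}^\sigma$.

The next lemma is the only place where stationarity is used.

**Lemma 3.2 (Essential estimate).** *For every integer $K\ge2$ there is $\varepsilon_K\in(0,1)$, depending only on $K,m,n,p,\Lambda,\Xi$, such that the following holds if $\Sigma$ is stationary and $W\le\varepsilon_K$.*

*Let $r$ be a scale, $t=2^{-K}r$ and $c\in\mathcal C_r\cap B_{2R}(x_0)$. Let $c_i$, $i\in I$, be the points of $\mathcal C_t$ in $B_{6r}(c)$, and put*

$$\mathcal A=a(c,r)^p+\sum_{i\in I}a(c_i,t)^p.$$

*Then*

$$\iint_{x\in B_r(c),\ t/2<s\le r}|\Xi|^p\,d\nu\le C\iint_{x\in B_{4r}(c)}b^p\,(k_r+k_t)\,d\nu+C\mathcal A+C\sum_{i\in I}\beta(c_i,t)^{p'},$$

*where $C$ does not depend on $K$.*

### 3.3 Conclusion of the proof of Theorem 3

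Let $M=2^K$ and $W\le\varepsilon_K$. We sum Lemma 3.2 over all scales $r$ and all $c\in\mathcal C_r\cap B_{2R}(x_0)$.

On the left, every pair with $x\in B_R(x_0)$ and $s\le R/(2M)$ is counted at least $K$ times. Indeed, it occurs for every scale $r\in[s,2Ms)$.

On the right, the balls $B_{6r}(c)$ of one scale have bounded overlap, and

$$\sum_r\big(k_r(s)+k_{r/M}(s)\big)\le C\min\{1,R/s\}^\sigma .$$

Only points $x\in B_{6R}(x_0)$ occur, so the first terms add up to at most $CW$. By (3.1) and Lemma 3.1, the others add up to at most $C(W+W^{p'})\le CW$. Hence

$$\iint_{x\in B_R(x_0),\ s\le R/(2M)}|\Xi|^p\,d\nu\le\frac CK\,W.\tag{3.3}$$

Take $L$ from Lemma 2.1 for $\eta=\frac18$, and put $\rho=R/(12LM)$. Apply that lemma with $D=\Sigma\cap B_\rho(x_0)$, $\delta=0$ and $2\rho$ in place of $\rho$. Then $D'\subset B_{3L\rho}(x_0)$, so (3.3) gives

$$\iint_{B_\rho(x_0)\times B_\rho(x_0)}b^p\,d\nu\le\Big(\frac{CL}K+\frac18\Big)W.$$

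Fix $K$ so large that the bracket is at most $\frac14$, and set $\varepsilon_0=\varepsilon_K$. For $\theta R\le\rho$, a comparison of the weights yields

$$W(x_0,\theta R)\le\iint_{B_\rho(x_0)\times B_\rho(x_0)}b^p\,d\nu+\Big(\frac{\theta R}\rho\Big)^\sigma W.$$

Choosing $\theta$ with $(12LM\theta)^\sigma=\frac14$ proves the theorem. ∎

### 3.4 Proof of Lemma 3.1

Write $f_x(\rho)=\lambda(B_\rho(x))$ and $q=p'-1>0$.

Let $x\in U_t$, and let $c$ be the first selected point of $\mathcal C_t$ with $|x-c|<t$. When $c$ was selected, $x$ was a competitor. Hence $f_x(t/10)\le f_c(t/10)$.

Since $t/4<|x-c|<t$, the balls $B_{t/10}(x)$ and $B_{t/10}(c)$ are disjoint and lie in $B_{2t}(x)$. It follows that $f_x(t/16)\le\frac12f_x(2t)$, and therefore

$$f_x(2t)^q\le C\big(f_x(2t)^q-f_x(t/16)^q\big).$$

The right-hand side is nonnegative at every scale, and its sum over all scales telescopes. Thus, for every $x$,

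$$\sum_{t:\ x\in U_t}f_x(2t)^q\le C\lambda(\mathbb R^n)^q.$$

If $x\in B_t(c)$, then $\beta(c,t)\le f_x(2t)$. Bounded overlap now gives

$$\sum_t\sum_{c\in\mathcal C_t}\beta(c,t)^{1+q}\le C\sum_t\int_{U_t}f_x(2t)^q\,d\lambda(x)\le C\lambda(\mathbb R^n)^{1+q}.\qquad∎$$

### 3.5 Proof of Lemma 3.2

Write $M=2^K=r/t$. No constant $C$ in this proof depends on $M$.

**Step 1: Reference planes.** Let $z$ be a reference point for $(c,r)$, with deviation

$$h(x)=|\tau_x-\tau_z|+r^{-1}|Q_z(x-z)|.$$

For $i\in I$ let $y_i$ be a reference point for $(c_i,t)$, with deviation $g_i$. Abbreviate $a_i=a(c_i,t)$, $P_i=P_{y_i}$, $Q_i=Q_{y_i}$ and $h_i=h(y_i)$.

For $x\in\Sigma\cap B_{8t}(c_i)$, the triangle inequality gives

$$h_i\le C\big(g_i(x)+h(x)\big),\qquad h(x)\le C\big(g_i(x)+h_i\big).\tag{3.4}$$

Average the $p$-th power of the first inequality over $B_t(c_i)$ and sum over $i$. By (3.2) and (3.1),

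$$\sum_{i\in I}h_i^p\le CM^m\mathcal A\le CM^mW.\tag{3.5}$$

We choose $\varepsilon_K$ so small that this implies

$$h_i\le M^{-2}\qquad\text{for all }i\in I.\tag{3.6}$$

**Step 2: Rigid approximations of a squeeze.** Take a cutoff function $0\le\chi\le1$ that equals $1$ on $B_r(c)$, is supported in the interior of $B_{2r}(c)$, and satisfies $|D^j\chi|\le Cr^{-j}$ for $j=1,2$. Put

$$Z(x)=Q_z(x-z),\qquad Y=\chi Z.$$

Then $|DY|\le C$ and $|D^2Y|\le C/r$. We approximate $Y$ by the infinitesimal rigid motions

$$V_i(x)=Y(y_i)+\omega_i(x-y_i),\qquad\omega_i=Q_i\,DY(y_i)\,P_i-\big(Q_i\,DY(y_i)\,P_i\big)^T.$$

We claim that, for $x\in\Sigma\cap B_{8t}(c_i)$,

$$t^{-1}|V_i(x)-Y(x)|+\big|(\omega_i-DY(x))P_x\big|\le C\big(g_i(x)+h_i/M\big).\tag{3.7}$$

At the cost of an error $Cg_i(x)$, we may replace $P_x$ by $P_i$ and $x$ by its projection onto the plane $y_i+\tau_{y_i}$. On the part of this plane within $B_{9t}(y_i)$ we have $|Z|\le Crh_i$ and $|Q_zP_i|\le Ch_i$. The second derivatives of $Y$ along the plane are therefore at most $Ch_i/r$.

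By Taylor's formula, the left-hand side of (3.7) is thus at most

$$C\big(g_i(x)+h_i/M+|(\omega_i-DY(y_i))P_i|\big).$$

The last term is quadratic. Indeed,

$$(\omega_i-DY(y_i))P_i=-P_i\,DY(y_i)\,P_i=-\chi(y_i)P_iQ_zP_i-P_iQ_zZ(y_i)\otimes P_i\nabla\chi(y_i).$$

Its norm is at most $Ch_i^2\le Ch_i/M$, by (3.6). This proves (3.7).

Let $I_0$ be the set of $i\in I$ with $c_i\in B_{5r}(c)$. The balls $B_t(c_i)$, $i\in I_0$, cover $\Sigma\cap B_{4r}(c)$. For $i\in I_0$ put

$$\alpha_i=\sum_{k:\ |c_k-c_i|\le4t}\big(a_k+h_k/M\big).$$

All indices $k$ in this sum belong to $I$. Since $p>m$, inequality (3.5) gives

$$\sum_{i\in I_0}\alpha_i^p\le C\mathcal A.\tag{3.8}$$

Neighboring rigid motions are close to each other. More precisely, if $i\in I_0$ and $|c_k-c_i|\le4t$, then

$$t^{-1}\sup_{B_{2t}(c_i)}|V_k-V_i|+|\omega_k-\omega_i|\le C\alpha_i.\tag{3.9}$$

To see this, use (3.2) to pick $x\in\Sigma\cap B_t(c_i)$ with $g_i(x)+g_k(x)\le C\alpha_i$. By (3.7), both $t^{-1}|V_k(x)-V_i(x)|$ and $|(\omega_k-\omega_i)P_x|$ are at most $C\alpha_i$. By antisymmetry, so is $|P_x(\omega_k-\omega_i)|$. Finally, $Q_i\omega_iQ_i=0$ implies $|Q_x\omega_iQ_x|\le Cg_i(x)$, and the same holds for $k$. This proves (3.9).

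**Step 3: The test field.** Let $\psi_i$ be the partition of unity from Lemma A.2 for $\mathcal C_t$. Define

$$X=\sum_{i\in I}\psi_iV_i.$$

Since $V_i=0$ unless $y_i\in B_{2r}(c)$, the field $X$ is smooth and supported in $B_{3r}(c)$.

For $i\in I_0$ we have $X-V_i=\sum_k\psi_k(V_k-V_i)$ on $B_{3t/2}(c_i)$. On this ball, (3.9) therefore gives

$$t^{-1}|X-V_i|+|DX-\omega_i|+t|D^2X|\le C\alpha_i.\tag{3.10}$$

Moreover, $X$ is a single rigid motion on each ball $B_{t/4}(c_k)$, $c_k\in\mathcal C_t$. Consequently,

$$|DX+DX^T|\le C\alpha_i\,\mathbf 1_{U_t}\qquad\text{on }\Sigma\cap B_t(c_i)\cap B_{4r}(c).\tag{3.11}$$

Define two functions on $\Sigma$ by

$$G=\mathbf 1_{B_{4r}(c)}\sum_{i\in I_0}(g_i+\alpha_i)\mathbf 1_{B_t(c_i)},\qquad H=\mathbf 1_{B_{4r}(c)}\,h.$$

By (3.2) and (3.8),

$$t^{-m}\int G^p\,d\mu+r^{-m}\int H^p\,d\mu\le C\mathcal A.\tag{3.12}$$

By (3.7) and (3.10), we have on $\Sigma$

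$$t^{-1}|X-Y|+|(DX-DY)P_x|\le CG.\tag{3.13}$$

**Step 4: Chords with $s\le t/2$.** Here $\ell[X]=0$ unless $x\in B_{4r}(c)$. In that case $x\in B_t(c_i)$ for some $i\in I_0$, and the segment from $x$ to $y$ lies in $B_{3t/2}(c_i)$.

We compare $\ell[X]$ with $\ell[DX(x)]$, using (2.5) and (3.10). Then we apply (2.6) and (3.11). The result is

$$|\ell[X]|\le Cb^{p-1}\frac st\,G(x)+Cb^p\sum_{i\in I_0}\alpha_i\mathbf 1_{U_t\cap B_t(c_i)}(x).\tag{3.14}$$

The last summand is the critical term. Its integral over these chords is at most

$$C\sum_{i\in I_0}\alpha_i\,\beta(c_i,t)\le C\mathcal A+C\sum_{i\in I}\beta(c_i,t)^{p'}.\tag{3.15}$$

**Step 5: Chords with $s>t/2$.** By (2.5) and (3.13),

$$|\ell[X]-\ell[Y]|\le Cb^{p-1}\big(G(x)+G(y)\big).\tag{3.16}$$

On $\Sigma$ we have $|Y|/r+|DY\,P_x|\le CH$. For $s>r$ this gives

$$|\ell[Y]|\le Cb^{p-1}\big(H(x)+H(y)\big).\tag{3.17}$$

Now let $t/2<s\le r$. We may assume that $x,y\in B_{3r}(c)$, since otherwise $\ell[Y]=0$ and $\chi(x)=0$. We have $|Z(x)|\le rh(x)$ and $|Q_ze|+|Q_zP_y|\le C(h(x)+b)$. The product rule for $Y=\chi Z$ then yields

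$$\frac{|Y(y)-Y(x)-DY(x)(y-x)|}s+\big|(DY(y)-DY(x))P_y\big|\le C\,\frac sr\,\big(h(x)+b\big).$$

Furthermore, $|DY(x)-\chi(x)Q_x|\le Ch(x)$. The three estimates of Lemma 2.2 give

$$\ell[Y]\ge p\chi(x)|\Xi|^p-Cb^p\big(b+h(x)\big)-Cb^{p-1}\frac sr\big(h(x)+b\big).\tag{3.18}$$

It remains to estimate the middle term. Let $x\in B_t(c_i)$ and $y\in B_t(c_k)$ with $i,k\in I_0$. By (3.4) and (3.6),

$$h(x)+h(y)\le C\big(G(x)+G(y)+M^{-2}\big).$$

Splitting $y-x$ at $y_i$ and $y_k$, we obtain

$$|Q_z(y-x)|\le Ct\big(g_i(x)+g_k(y)\big)+Cr(h_i+h_k)\le Ct\big(G(x)+G(y)+M^{-1}\big).$$

Since $b\le C(h(x)+h(y)+|Q_ze|)$ and $s>t/2$, it follows that

$$b+h(x)\le C\big(G(x)+G(y)+M^{-1}\big).$$

Now $b$ is bounded and $M^{-1}<2s/r$. Hence

$$b^p\big(b+h(x)\big)\le Cb^{p-1}\big(G(x)+G(y)\big)+Cb^p\frac sr.\tag{3.19}$$

**Step 6: Using stationarity.** We insert (3.14)–(3.19) into the equation $\iint\ell[X]\,d\nu=0$. Since $b$ and $\nu$ are symmetric, terms with $G(y)$ or $H(y)$ have the same integrals as those with $G(x)$ or $H(x)$. Using $s/r\le k_r(s)$ for $s\le r$, we arrive at

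$$\begin{aligned}
\iint_{t/2<s\le r}\chi(x)|\Xi|^p\,d\nu\le{}&C\iint b^{p-1}\Big(\min\Big\{1,\frac st\Big\}G(x)+\min\Big\{1,\frac sr\Big\}H(x)\Big)\,d\nu\\
&+C\iint_{x\in B_{4r}(c)}b^pk_r\,d\nu+C\mathcal A+C\sum_{i\in I}\beta(c_i,t)^{p'}.
\end{aligned}$$

Lemma A.1 and (3.12) bound the first term on the right as required. ∎

## 4 Regularity and rigidity: Proofs of Theorems 2 and 4

### 4.1 Proof of Theorem 2

For $R\le1$ we have

$$W(x_0,R)\le\iint_{s\le2\sqrt R}b^p\,d\nu+R^{\sigma/2}\iint b^p\,d\nu .$$

By Theorem 1, this tends to zero as $R\to0$, uniformly in $x_0$. Choose $\alpha\in(0,1)$ with $\theta^{\alpha p}\ge\frac12$. Iterating Theorem 3 gives

$$a(x,\rho)\le C\rho^\alpha\qquad\text{for all }x\in\Sigma\text{ and }\rho\le\rho_0.$$

For the rest of this proof, $C$ and $\rho_0$ may depend on $\Sigma$.

We conclude by Campanato's argument. Let $y$ and $y'$ be reference points for $(x,\rho)$ and $(x',\rho')$, where $|x-x'|\le\rho$ and $\rho/2\le\rho'\le\rho$. By (3.2), there is a point of $\Sigma\cap B_{\rho'}(x')$ at which both deviations are at most $C\rho^\alpha$. Therefore

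$$|\tau_y-\tau_{y'}|+\rho^{-1}|Q_y(y'-y)|\le C\rho^\alpha.\tag{4.1}$$

Apply (4.1) with $x'=x$ along the radii $2^{-j}\rho$. The reference points converge to $x$. Their planes converge to a plane $\tau_x^*$, which by (4.1) does not depend on $\rho$. Summation gives

$$|\tau_x^*-\tau_y|+\rho^{-1}|Q_y(x-y)|\le C\rho^\alpha .$$

Using (4.1) once more with $\rho=\rho'=|x-x'|$, we find that all $x,x'\in\Sigma$ with $|x-x'|\le\rho_0$ satisfy

$$|\tau_x^*-\tau_{x'}^*|\le C|x-x'|^\alpha,\qquad|Q_{\tau_x^*}(x'-x)|\le C|x-x'|^{1+\alpha}.\tag{4.2}$$

Fix $x_0\in\Sigma$ and translate it to the origin. For small $\rho$, (4.2) shows that $\Sigma\cap B_\rho(0)$ is the graph of a Lipschitz map $f$ over a compact set $D\subset\tau_0^*$. The plane $\tau^*$ at the point over $u\in D$ is the graph of a linear map $F(u)$. Again by (4.2),

$$|F(u)-F(u')|\le C|u-u'|^\alpha,\qquad|f(u')-f(u)-F(u)(u'-u)|\le C|u-u'|^{1+\alpha}.$$

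Whitney's extension theorem [St, Chapter VI, Theorem 4] states that data on a closed set with these two properties are the restriction of a $C^{1,\alpha}$-map and its derivative. This proves the first assertion.

If $\Sigma$ is a topological $m$-manifold, invariance of domain shows that $D$ is a neighborhood of $0$ in $\tau_0^*$. This proves the second. ∎

### 4.2 Proof of Theorem 4

Suppose first that $\Sigma$ is unbounded. If $\varepsilon_1$ is small, Theorem 1 gives $W(x_0,R)\le\varepsilon_0$ for all $R$. Iterating Theorem 3 from the radius $\theta^{-j}R$, we obtain $W(x_0,R)\le2^{-j}\varepsilon_0$ for every $j$. Hence $b=0$ almost everywhere. Since $\Sigma$ is the support of $\mu$, it lies in an $m$-plane.

If $\Sigma$ is compact, we may assume that $0\in\Sigma$. Let $\iota(x)=x/|x|^2$. By Lemma A.3, the set $\Sigma'=\iota(\Sigma\setminus\{0\})$ is admissible and unbounded. The angle $\vartheta$ and the measure $\nu$ are Möbius invariant [KS], so $\Sigma'$ has the same energy as $\Sigma$.

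The set $\Sigma'$ stays away from the origin. It therefore suffices to vary it by compactly supported fields that vanish near $0$. Conjugation by $\iota$ turns such a variation into a variation of $\Sigma$ as in Theorem 1. Thus $\Sigma'$ is stationary, and the first case applies to it. ∎

## A Appendix

We collect the elementary facts about admissible sets used above. Splitting into dyadic annuli, (1.1) gives, for $x\in\Sigma$ and $\gamma,\rho>0$,

$$\int_{s\le\rho}s^{\gamma-m}\,d\mu(y)\le C_\gamma\rho^\gamma,\qquad\int_{s>\rho}s^{-\gamma-m}\,d\mu(y)\le C_\gamma\rho^{-\gamma}.\tag{A.1}$$

With $N=(2\Lambda^2)^{1/m}$, it also gives

$$\mu\big(B_{N\rho}(x)\setminus B_\rho(x)\big)\ge\rho^m\qquad\text{if }N\rho\le\operatorname{diam}\Sigma.\tag{A.2}$$

**Lemma A.1 (Off-scale terms).** *For a measurable function $u\ge0$ on $\Sigma$ and $\rho>0$,*

$$\iint b^{p-1}\min\Big\{1,\frac s\rho\Big\}\,u(x)\,d\nu\le\iint_{u(x)\ne0}b^pk_\rho\,d\nu+C\rho^{-m}\int u^p\,d\mu .$$

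*Proof.* Young's inequality gives $b^{p-1}v\le b^pk_\rho+v^pk_\rho^{1-p}$ for $v\geq0$. Since $\sigma(p-1)<\min\{m,p-m\}$, (A.1) yields

$$\int\min\{1,s/\rho\}^p\,k_\rho(s)^{1-p}\,s^{-2m}\,d\mu(y)\le C\rho^{-m}.\qquad∎$$

**Lemma A.2 (Partition of unity).** *Let $\{c_i\}$ be a finite $t$-separated set. There are smooth functions $\psi_i\geq0$ with the following properties.*

- *Each $\psi_i$ is supported in $B_{2t}(c_i)$ and satisfies $|D^j\psi_i|\le Ct^{-j}$ for $j\le2$.*
- *We have $\sum_i\psi_i=1$ on $\bigcup_iB_{3t/2}(c_i)$.*
- *We have $\psi_i=1$ on $B_{t/4}(c_i)$.*

*Proof.* Choose smooth cutoff functions $\phi$ and $\zeta$ with values in $[0,1]$. Let $\phi=1$ on $B_{3/2}(0)$, with support in $B_2(0)$. Let $\zeta=1$ on $B_{1/4}(0)$, with support in $B_{1/3}(0)$. Put

$$\phi_i(x)=\phi\Big(\frac{x-c_i}t\Big)\prod_{k\ne i}\Big(1-\zeta\Big(\frac{x-c_k}t\Big)\Big).$$

At each point of $\bigcup_iB_{3t/2}(c_i)$, the function $\phi_i$ belonging to a nearest center equals $1$. On $B_{t/4}(c_i)$, all $\phi_k$ with $k\ne i$ vanish.

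Take a smooth function $\Theta\ge\frac12$ with $\Theta(u)=u$ for $u\ge1$, and set $\psi_i=\phi_i/\Theta\big(\sum_k\phi_k\big)$. The derivative bounds follow from bounded overlap. ∎

**Lemma A.3 (Inversion).** *If $\Sigma$ is compact and admissible and $0\in\Sigma$, then $\iota(\Sigma\setminus\{0\})$ is unbounded and admissible, with a constant depending only on $m$ and $\Lambda$.*

*Proof.* The set is closed and rectifiable, and it is unbounded by (A.2). For $D\subset\Sigma\setminus\{0\}$ we have $\mathcal H^m(\iota(D))=\int_D|w|^{-2m}\,d\mu(w)$.

Let $x'=\iota(x)$ with $x\in\Sigma\setminus\{0\}$. If $\rho\le|x'|/2$, the preimage of $B_\rho(x')$ lies between $B_{\rho|x|^2/2}(x)$ and $B_{2\rho|x|^2}(x)$, and $|w|$ is comparable to $|x|$ on it. This gives both bounds in (1.1) for these radii. After adjusting the constant, it also gives the lower bound for $\rho\le2N|x'|$.

If $\rho>|x'|/2$, the preimage lies in $\{|w|\ge1/(3\rho)\}$, and (A.1) gives the upper bound.

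If $\rho>2N|x'|$, the preimage contains the annulus $\{2/\rho<|w|\le2N/\rho\}$. Here $2N/\rho<|x|\le\operatorname{diam}\Sigma$, so (A.2) gives the lower bound. ∎
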